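\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The cubic moment of degree two $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L$-function of a holomorphic or Maass cusp form $f$ of arbitrary level satisfies
\[
\int_0^T|L(\tfrac12+it,f)|^3\,dt\ll_{f,\eps}T^{\frac{19}{16}+\eps}.
\]
The classical exponent is $\frac54$. The argument also covers $\zeta(s)^2$, where it improves the exponent $\frac54-\frac1{60}$ of de Faveri and Pandey. We play the modularity of $f$ against an uncertainty principle for curved phases, which we derive from refined decoupling. Along the way we prove the analogue, for cusp forms of every level, of Iwaniec's theorem on unions of short intervals.
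\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a holomorphic cusp form of integral weight, or a Maass cusp form of weight zero, for $\Gamma_0(q)$ with any nebentypus. Let $L(s,f)=\sum a_nn^{-s}$ be normalized to have critical line $\Re s=\frac12$. For a newform, the Lindel\"of hypothesis is equivalent to a bound $T^{1+\eps}$ for all of the moments
\[
M_k(T,f):=\int_0^T|L(\tfrac12+it,f)|^k\,dt,
\]
and this is known for $k\le2$. Jutila \cite{J87} proved $M_6(T,f)\ll T^{2+\eps}$ for holomorphic forms of level one, and Pearce-Crump \cite{PC} recently removed the restriction on the level. Interpolation gives $M_3(T,f)\ll T^{5/4+\eps}$. Our main result removes a quarter of the distance from this exponent to the conjectured one.

\begin{theorem}[Cubic moment bound]\label{thm:cubic}
For every $f$ as above, $T\ge1$ and $\eps>0$, we have
\[
M_3(T,f)\ll_{f,\eps}T^{\frac{19}{16}+\eps}.
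\]
\end{theorem}

This applies, for example, to every elliptic curve over $\mathbb Q$. The proof uses neither Hecke operators nor the Ramanujan conjecture.

From now on $L(s)=\sum a_nn^{-s}$ denotes either $L(s,f)$ or $\zeta(s)^2$. Let $N(T,V)$ be the largest number of $1$-spaced points $t\in[T,2T]$ with $|L(\frac12+it)|\ge V$. The mean square gives $N(T,V)\ll T^{1+\eps}V^{-2}$, and the sixth moment improves on this only for $V>T^{1/4}$. We lower that threshold to $T^{3/16}$.

\begin{theorem}[Large value estimate]\label{thm:large}
For $T,V\ge1$ and $\eps>0$, we have
\[
N(T,V)\ll_{L,\eps}T^\eps\min\big(T^{\frac{19}{16}}V^{-3},\,T^2V^{-6}\big).
\]
\end{theorem}

The second bound extends the sixth moment estimate of \cite{PC} to Maass forms. The first has the following consequences in degree three.

\begin{corollary}\label{cor:zeta}
For every non-Galois cubic field $K$, $T\ge1$ and $\eps>0$, we have
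\[
\int_0^T|\zeta_K(\tfrac12+it)|^2\,dt\ll_{K,\eps}T^{\frac{19}{16}+\eps}
\qquad\text{and}\qquad
\int_0^T|\zeta(\tfrac12+it)|^6\,dt\ll_\eps T^{\frac{19}{16}+\eps}.
\]
\end{corollary}

\subsection{On earlier moment bounds}

For the sixth moment of zeta, the exponent $\frac54$ comes from Heath-Brown's twelfth moment \cite{HB}. It stood until de Faveri and Pandey \cite{dFP} lowered it to $\frac54-\frac1{60}$. They pass by positivity from $|\zeta|^2$ to a short second moment, and expand the latter with Atkinson's formula. The resulting sums are treated by duality, stationary phase, and an additive energy bound in the style of Guth and Maynard \cite{GM}. Their work is our starting point. Its first step has no counterpart for a cusp form, so we apply duality to the modular relation itself. The exponent $\frac{19}{16}$ lies below $\frac65$, a threshold that Iwaniec \cite{I24} singled out in connection with zero density estimates.

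We need to know that large values cannot crowd into a few intervals. For $\zeta^2$ this is Iwaniec's theorem \cite[Theorem 4]{I80}: if $\cA\subset[T,2T]$ is a union of intervals of length $Z\ge T^{1/2}$, then
\begin{equation}\label{eq:iw}
\int_{\cA}|L(\tfrac12+it)|^2\,dt\ll T^\eps\big(|\cA|+T|\cA|^{1/2}Z^{-1}\big).
\end{equation}
Jutila \cite{J91} found a proof without spectral theory. In \S\ref{sec:short} we follow his strategy to obtain \eqref{eq:iw}, for $Z\le T^{3/4}$, for all the cusp forms above.

\subsection{A mean value bound for curved phases}

Call a finite family $(\phi_p)_{p\in\cP}$ of smooth real functions on $[-2,2]$ \emph{admissible at scale $S$} if $\phi_p^{(k)}\ll_kS$ for $k\ge2$, and the differences $\phi_{pp'}=\phi_p-\phi_{p'}$ satisfy
\begin{equation}\label{eq:adm}
\phi_{pp'}^{(k)}(y')\ll_k|\phi'_{pp'}(y)|+|\phi''_{pp'}(y)|\qquad\text{for all }y,y'\text{ and }k\ge1.
\end{equation}
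Put $d(p,p')=|\phi'_{pp'}(0)|+|\phi''_{pp'}(0)|$, and let $Q(r)$ be the largest number of $p\in\cP$ in a $d$-ball of radius $r$. The following estimate takes the place of an additive energy bound.

\begin{theorem}\label{thm:mean}
Let $T^{1/10}\le S\le T$ and $S^{1/2}\le\Delta\le T$, and let $(\phi_p)$ be admissible at scale $S$, with $|\cP|\ll T^2$. Suppose that, for every $y$, each interval of length $\Delta$ contains at most $B$ of the numbers $\phi_p'(y)$. Then for $|c_p|\le1$,
\[
\int_{-1}^1\Big|\sum_{p\in\cP}c_pe(\phi_p(y))\Big|^2dy\ll_\eps T^\eps|\cP|\bigg(Q(1)^{\frac13}\Big(\frac{BS^{1/2}}\Delta\Big)^{\frac23}+S^{\frac12}\max_{S^{1/2}\le r\le\Delta}\frac{Q(r)}r\bigg).
\]
\end{theorem}

Its proof combines known ideas. The first term comes from the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}, in the weighted form of Carbery, Iliopoulou and Wang \cite{CIW}; see \cite{ILX} for variable coefficient versions. Heavy wave packets are set aside as in \cite{GIOW}, and counted by the high--low method of \cite{GSW}. Nonlinearity of a phase also drives the fractal uncertainty principle of Cohen and Dyatlov \cite{CD}.

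\subsection{Notation}

We write $e(x)=e^{2\pi ix}$ and take $T$ large. The relation $A\prec B$ means that $A\ll_\eps T^\eps B$ for every $\eps>0$. Auxiliary factors $T^\eps$ in the proofs are arbitrarily small powers, and are absorbed by $\prec$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$, and such errors are dropped. A function is \emph{smooth at scale $\ell$} if its $j$-th derivative is $O_j(\ell^{-j})$ for all $j\ge0$. Implied constants may depend on $L$. We use stationary phase in the uniform version of \cite{KPY}.

\section{Sketch of the proof}

This section is informal, and ignores small powers of $T$. Suppose that $|L(\frac12+it)|\ge V$ on an evenly spread set $\cW\subset[T,2T]$ of size $R=T/V^2$. We want to show that $R\ge T^{5/8}$.

The function $L(\frac12+it)$ is essentially the Mellin transform of a distribution $\tau$ that is invariant under $\Gamma_0(q)$. Thus $\tau$ correlates with a function $g$ whose Mellin transform lives on $\cW$, and hence with every translate of $g$. These translates cannot all be orthogonal. So some nontrivial translate also has much of its Mellin transform on $\cW$. That transform is
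\[
T^{-1/2}\sum_{t\in\cW}c_te(\Phi(t,t')),\qquad|\partial_t\partial_{t'}\Phi|=(t^2+t'^2-2\sigma tt')^{-1/2}.
\]
Concentration on $\cW$ remains visible after averaging the square of this sum over intervals slightly shorter than $H=T/R$. The averaging keeps only the pairs $p=(t_1,t_2)$ with $|t_1-t_2|\le R$, of which there are $R^3/T$. With $\phi_p=\Phi(t_1,\cdot)-\Phi(t_2,\cdot)$, the off-diagonal sum $\sum_pc_pe(\phi_p)$ must therefore have mean square at least $R^2$.

Since $\partial_t\partial_{t'}\log|\partial_t\partial_{t'}\Phi|\ne0$, the $\phi_p$ are admissible at scale $S=R$. Theorem \ref{thm:mean}, with $\Delta=H$ and $B=R$, gives
\[
R^2\ll\frac{R^3}T\Big(\frac{R^{5/3}}{T^{2/3}}+R^{1/2}\Big),
\]
so that $R\gg T^{5/8}$. Most of the remaining work is needed because $\cW$ may be unevenly spread, and may carry only a small part of the mean square.

\section{Preliminary lemmas}

There are $\nu\in\mathbb C$ and a $1$-periodic distribution $\tau$, whose $n$-th Fourier coefficient is $a_nn^\nu$ for $n\ge1$, such that
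\begin{equation}\label{eq:aut}
\tau(\gamma x)=\psi(d)(cx+d)^{1+2\nu}\tau(x)\quad\text{on }\{cx+d>0\},\qquad\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_0(q).
\end{equation}
Here $\psi$ is the nebentypus. For a cusp form, $\tau$ is its boundary distribution \cite{MS}; in the holomorphic case it is simply $f(x+i0)$. For $\zeta^2$ take $q=1$, $\nu=0$, and the value at $s=1$ of
\[
\sum_{c\ge1}\sum_{a\in\Z}c^{-s}\delta_{a/c}=\zeta(s-1)+\sum_{n\ne0}\sigma_{1-s}(|n|)e(nx).
\]
The left side has weight $2-s$ for $\Re s>2$, so \eqref{eq:aut} follows by continuation.

We always write $x=e^u$. Fix $\chi\in C_c^\infty(\R)$, let $1\ll Y\ll T$, and put $\chi_Y(u)=\chi(u-\log Y)$. Define
\[
\cL(g)=T^{-\nu}\int\tau(e^u)e^{(\nu+\frac12)u}g(u)\,du,\qquad L_Y(t)=\cL\big(\chi_Y(u)e(-tu)\big).
\]
The Fourier transform of $L_Y$ is supported in an interval of bounded length. Hence $|L_Y(t)|^2$ is bounded by its integral over a $T^\eps$-neighborhood of $t$.

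\begin{lemma}[Dyadic pieces]\label{lem:afe}
Let $t\asymp T$. Then
\begin{equation}\label{eq:poly}
L_Y(t)=\sum_na_nn^{-\frac12+2\pi it}w_t(nY/T),
\end{equation}
with $w_t$ smooth at scale $1$ and supported in a fixed compact subset of $(0,\infty)$. For a suitable $\chi$,
\[
|L(\tfrac12+2\pi it)|\prec1+\max|L_Y(t+v)|.
\]
The maximum is over $|v|\le T^\eps$, over dyadic $Y$, and over two forms of the same type as the original one.
\end{lemma}

\begin{proof}
Insert the Fourier series of $\tau$. The phase $nx-t\log x$ is stationary at $x=t/n$, and this gives \eqref{eq:poly}. Conversely, apply stationary phase to the Fourier transform of $\xi^{-1/2-\nu+2\pi it}w_t(\xi Y/T)$. It shows that any sum of the shape \eqref{eq:poly} equals $\cL(A_t(u-\log Y)e(-tu))$, with $A_t$ smooth at scale $1$ and of fixed compact support. Take $\chi=1$ on that support and apply Fourier inversion to $A_t$. The sum is then $\prec\max_v|L_Y(t+v)|$.

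Finally, use the approximate functional equation with a compactly supported weight, so that both sums have length $O(T)$. After conjugating one of them, their dyadic pieces have the shape \eqref{eq:poly}.
\end{proof}

Say that $\gamma\in\Gamma_0(q)$ is \emph{regular at $u$} if $x\asymp\gamma x\asymp Y$ and $cx+d\asymp1$, all three being positive. Its \emph{shear} is $J_\gamma=|c|Y$ if $c\ne0$, and $J_\gamma=|b|/Y$ if $c=0$. Put $G_\gamma(u)=\log\gamma x$ and $z=1/G_\gamma'=(ax+b)(cx+d)/x$. With $\sigma=ad+bc$, a computation gives
\begin{equation}\label{eq:z}
\frac{z'}z=\frac{2cx}{cx+d}+\frac1z-1,\qquad z'^2=z^2-2\sigma z+1.
\end{equation}
If $\gamma$ is regular on the support of $g$, define $\gamma g$ by $(\gamma g)(G_\gamma(u))=\overline{\psi(d)}z(u)^{1/2-\nu}g(u)$. This is compatible with composition, and \eqref{eq:aut} gives
\begin{equation}\label{eq:inv}
\cL(\gamma g)=\cL(g),\qquad\|\gamma g\|_2\asymp\|g\|_2.
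\end{equation}

\begin{lemma}[Covering]\label{lem:cover}
Let $1\le J\le T$. There is a list of matrices $\gamma$ with $J_\gamma\ll J$, each occurring $O(1)$ times, and of functions $0\le\omega_\gamma\le1$ smooth at scale $1/J$, with the following properties. Each $\gamma$ is regular on the support of $\chi_Y\omega_\gamma$. An interval of length $1/J$ meets $O(J)$ of these supports. On the support of $\chi_Y$, the sum $\sum\omega_\gamma$ is a constant $\succ J$.
\end{lemma}

\begin{proof}
If $Y\ge J$, take the translations by $j\lceil Y/J\rceil$ for $1\le j\le J$, with $\omega_\gamma=1$. Otherwise fix a smooth $\omega\ge0$ supported in $[1,3]$, with $\sum_{j}\omega(\cdot+j)=1$. For each prime $p\in(J/Y,2J/Y]$ put $c=qp$. For each $j\in\Z$ let $d$ be the least integer $\ge j$ coprime to $c$, so that $d=j+O(1)$. Take the $\lceil Y\rceil$ matrices with bottom row $(c,d)$ and $0\le a/c-Y-2<\lceil Y\rceil$, each with $\omega_\gamma=\omega(cx+j)$. Discard those with $\chi_Y\omega_\gamma=0$.
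\end{proof}

We fix the constants in the definition of regularity large enough to cover quotients of two such matrices. Then we fix a large constant $C_0$. Let $\cG$ consist of the matrices, regular somewhere, that either have $c\ne0$ and $C_0\le J_\gamma\ll J$, or are translations by a nonzero multiple of $\lceil Y/J\rceil$.

Choosing $c$, $d$, $a$ in turn shows that there are $O(J'^2)$ somewhere regular matrices with $c\ne0$ and $J_\gamma\le J'$, of which $O(J')$ are regular at a given point. Hence
\begin{equation}\label{eq:G}
\sum_{\gamma\in\cG}J_\gamma^{-1}\prec J,\qquad\#\{\gamma\in\cG:\gamma\text{ or }\gamma^{-1}\text{ is regular at }u\}\ll J.
\end{equation}
For $\gamma\in\cG$ put $(\Lambda,T_\gamma)=(J_\gamma,T)$ if $c\ne0$, and $(\Lambda,T_\gamma)=(1,TJ_\gamma)$ if $c=0$. Let $A_\gamma$ be a cutoff, smooth at scale $1/\Lambda$, that equals $1$ where $\gamma$ is regular and is supported where $\gamma$ is regular with larger constants.

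\begin{lemma}[Stationary phase]\label{lem:kernel}
Let $J\le T^{3/4}$, $\gamma\in\cG$ and $t\asymp T$. Then
\[
\int A_\gamma(u)e(t'u-tG_\gamma(u))\,du=(TJ_\gamma)^{-1/2}A(t,t')e(\Phi(t,t')),
\]
up to a negligible error that decays rapidly in $t'$. Here $A$ is smooth at scale $T_\gamma$ in $t'$. It is supported on $t'\asymp T$, and also on $|t-t'|\asymp T_\gamma$ if $c=0$. Moreover
\begin{equation}\label{eq:mixed}
|\partial_t\partial_{t'}\Phi|=(t^2+t'^2-2\sigma tt')^{-1/2},
\end{equation}
where $\sigma=1$ if $c=0$, and $\sigma<0$ with $|\sigma|\asymp J_\gamma^2$ otherwise.
\end{lemma}

\begin{proof}
By \eqref{eq:z} we have $z\asymp1$ and $|z'|\asymp J_\gamma$, which gives the size of $\sigma$. Also $z^{(j)}\ll_jJ_\gamma\Lambda^{j-1}$ for $j\ge1$. Thus the phase has at most one stationary point, given by $z(u)=t/t'$, and its second derivative has size $TJ_\gamma\gg T^{1/4}\Lambda^2$. Stationary phase gives the expansion. Finally $\partial_{t'}\Phi=u$ and $\partial_tu=1/(t'z')$, so \eqref{eq:mixed} follows from \eqref{eq:z}.
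\end{proof}

\section{Unions of short intervals}\label{sec:short}

By Lemma \ref{lem:afe}, the next result implies \eqref{eq:iw} for $Z\le T^{3/4}$. It also contains the bound $\int_{t\asymp T}|L_Y|^2\prec T$.

\begin{proposition}\label{prop:short}
Let $T^{1/2}\le Z\le T^{3/4}$, and let $\cA$ be a union of intervals of length $Z$ on which $t\asymp T$. For every fixed cutoff $\chi$,
\[
\int_\cA|L_Y(t)|^2\,dt\prec|\cA|+T|\cA|^{1/2}Z^{-1}.
\]
\end{proposition}

\begin{proof}
For $\zeta^2$ this follows from Iwaniec's theorem, by Mellin inversion in \eqref{eq:poly}. For a cusp form we have Wilton's bound $\sum_{n\le M}a_ne(n\alpha)\ll M^{1/2}\log2M$ (see \cite[Theorem 8.1]{Ibook} for Maass forms). If $Y\ge Z$, then \eqref{eq:poly} has length $O(Z)$, and the mean value theorem suffices. So assume $Y<Z$, and put
\[
C=Z/Y,\qquad N=T/Z.
\]
Let $b\ge\mathbf 1_\cA$ be a sum of $O(|\cA|/Z)$ functions $\beta((t-t_i)/Z)$. Here the $t_i$ are $Z$-spaced, and $\beta\ge0$ is a Schwartz function with $\widehat\beta$ compactly supported.

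Fix $c=qp$ as in the proof of Lemma \ref{lem:cover}, with $J=Z$, and split $L_Y$ using the functions $\omega(cx+j)$. Their supports in $u$ have length $\asymp1/Z$ and bounded overlap, so the pieces are almost orthogonal for the measure $b(t)\,dt$. In each piece apply \eqref{eq:aut} and substitute $\gamma x=a/c-v/C$. Then $v\asymp1$, $|d|\asymp Z$, and
\[
t\log x=t\log(|d|/c)+w/v+O(T/Z^2),\qquad w=tC/(c|d|)\asymp N.
\]
The error term is smooth at scale $1$ in $v$. Only frequencies $n\asymp T/Y$ of $\tau$ contribute. By Wilton's bound, we may thus replace $\tau$ by $(T/Y)^{\nu+1/2}\varphi$, where $\varphi\prec1$ is a trigonometric polynomial of degree $O(T/Y)$.

Expand the amplitude in a Fourier integral in $1/v$. The piece is then $\prec Z^{-1/2}\Sigma(a/c,w)$, where for a fixed cutoff $A$ we set
\[
\Sigma(\alpha,w)=N^{1/2}\sup\Big|\int\varphi(\alpha'-v/C)A(v)e(-w'/v)\,dv\Big|.
\]
The supremum is over $\alpha'=\alpha+O(Y/T)$ and $|w'-w|\le T^\eps$. We claim that
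\begin{equation}\label{eq:L24}
\int_{w\asymp N}\Sigma(\alpha,w)^2\,dw\prec N,\qquad\sum_\alpha\int_{w\asymp N}\Sigma(\alpha,w)^4\,dw\prec\frac{NT}Y=CN^2,
\end{equation}
where the sum is over any $Y/T$-spaced subset of $\R/\Z$.

The supremum is harmless, because the integral is band-limited in $\alpha'$ and $w'$ at the corresponding scales. The first bound is Plancherel's theorem. For the second we use the Carleson--Sj\"olin--H\"ormander theorem \cite{H}. It states that an oscillatory integral operator from $\R$ to $\R^2$, with phase $N\Psi(\mathbf x,v)$ and $\det(\partial_v\nabla_{\mathbf x}\Psi,\partial_v^2\nabla_{\mathbf x}\Psi)\ne0$, has $L^\infty\to L^4$ norm $O_\eps(N^{-1/2+\eps})$. After rescaling, it applies on each $\alpha$-interval of length $1/C$, with $\Psi=x_2/(v-x_1)$.

Averaging over $p$ and changing the sign of $d$, we obtain
\begin{equation}\label{eq:sample}
\int_\cA|L_Y|^2\prec\frac1C\sum_{\substack{c\asymp C,\ d\asymp Z\\(c,d)=1}}\int_{w\asymp N}b(wcd/C)\,\Sigma(-\bar d/c,w)^2\,dw.
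\end{equation}

\emph{Case 1: $Y\ge Z^2/T$.} An arc of length $Y/T$ now contains $O(1)$ of the fractions. Put $\ell=wc^2/C\asymp T/Y$. Poisson summation gives
\[
\sum_{d\equiv d_0\ (c)}b(wcd/C)=\frac1\ell\sum_k\widehat b(k/\ell)e(kd_0/c),
\]
where only $k\ll\ell/Z\ll c$ occur. By \eqref{eq:L24}, the term $k=0$ contributes $\prec|\cA|$ to \eqref{eq:sample}. The square of the remaining part, summed over $c,d_0$ and integrated over $w$, is
\[
\ll\sum_cc\sum_{0<|k|\ll c}\int\ell^{-2}|\widehat b(k/\ell)|^2\,dw\prec C^2N\frac YT\|b\|_2^2\ll C|\cA|.
\]
By Cauchy--Schwarz and \eqref{eq:L24}, that part contributes $\prec N|\cA|^{1/2}$.

\emph{Case 2: $Y<Z^2/T$.} Divide $\R/\Z$ into arcs of length about $Y/T$. By Cauchy--Schwarz and \eqref{eq:L24}, it suffices to prove
\begin{equation}\label{eq:pairs}
\frac1Z\sum_{\|\bar d/c-\bar d'/c'\|\ll Y/T}\int b(t)b(\varrho t)\,dt\prec C|\cA|+\frac{C|\cA|^2}{N^2},\qquad\varrho=\frac{c'd'}{cd}.
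\end{equation}
As in Bombieri--Iwaniec \cite{BI}, we attach a matrix to each pair. Complete the two rows to $\gamma,\gamma'\in\mathrm{SL}_2(\Z)$ with $a/c-a'/c'\ll Y/T$. Then $(c',d')=(c,d)M$, where $M=\gamma^{-1}\gamma'$ has lower left entry $k\ll K:=Z^2/(TY)$.

If $k\ne0$, the diagonal entries of $M$ are $O(|k|Y)$ and mutually inverse modulo $k$. So there are $O(|k|Y^2)$ choices of $M$. For fixed $M$ and $c$ we have $\partial_d\log\varrho=2k/c'+O(1/Z)$. Hence, if $|k|Y$ exceeds a large constant, an interval of length $1/N$ contains $\varrho$ for $O(1+C/(|k|N))=O(K/|k|)$ values of $d$.

If $k=0$, then $\varrho=1+jc/d$ with $j\ll Y$. For $j\ne0$ the corresponding count is $O(KY^2/|j|)$.

Altogether, these cases place $\prec CK^2Y^2$ values of $\varrho$ in each interval of length $1/N$. For fixed $t\asymp T$, the suprema of $b(\varrho t)$ over these intervals have sum $O(|\cA|/Z)$. Their contribution to \eqref{eq:pairs} is therefore $\prec CK^2Y^2|\cA|^2/Z^2=C|\cA|^2/N^2$. There remain $O(1)$ matrices $M$, including the identity. They give $O(CZ)$ pairs, and contribute $O(C|\cA|)$.
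\end{proof}

\section{Proof of Theorem \ref{thm:mean}}

Fix a real $\vartheta\in C_c^\infty(-1,1)$ with $\sum_j\vartheta(\cdot-j)^2=1$. The \emph{packets at scale $S$} are the functions
\[
g_\pi(y)=2^{-1/2}S^{1/4}\vartheta\big(S^{1/2}(y-y_\pi)\big)e(\xi_\pi y).
\]
Here $y_\pi$ runs over a translate of $S^{-1/2}\Z$, and $\xi_\pi$ over $\frac12S^{1/2}\Z$. They form a Parseval frame. Write $p\sim\pi$ if $|\phi_p'(y_\pi)-\xi_\pi|\le T^\eps S^{1/2}$, and let $m(\pi)=\#\{p:p\sim\pi\}$. For an admissible family, $\langle g_\pi,e(\phi_p)\rangle$ is $O(S^{-1/4})$, and it is negligible unless $p\sim\pi$.

We first take the quadratic phases $\phi_{\mathbf x}(y)=x_1y+x_2y^2$, with $x_2\ll S$. The condition $\mathbf x\sim\pi$ then defines a tube. Refined decoupling \cite[Theorem 4.2]{GIOW} says the following in this normalization. Suppose that $g=\sum_{\pi\in\Pi}\alpha_\pi g_\pi$, with $y_\pi\ll1$ and $|\alpha_\pi|\asymp\alpha$, and that each point of a set $E$ lies in at most $M$ of the tubes. Then
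\begin{equation}\label{eq:ref}
\int_E|\langle g,e(\phi_{\mathbf x})\rangle|^6\,d\mathbf x\prec M^2\alpha^6|\Pi|.
\end{equation}
In the next two lemmas we omit negligible multiples of $\sum|\alpha_\pi|^2$.

\begin{lemma}[Carbery--Iliopoulou--Wang]\label{lem:ciw}
Let $g=\sum\alpha_\pi g_\pi$, with $y_\pi\ll1$. Consider $1$-spaced points $\mathbf x$ with $x_2\ll S$, carrying integer weights $m_{\mathbf x}\ge1$ of total $T^{O(1)}$. Then
\[
\sum_{\mathbf x}m_{\mathbf x}^{2/3}|\langle g,e(\phi_{\mathbf x})\rangle|^2\prec\sum_\pi|\alpha_\pi|^2\Big(\sum_{\mathbf x\sim\pi}m_{\mathbf x}\Big)^{2/3}.
\]
\end{lemma}

\begin{proof}
We recall the argument of \cite{CIW}. By dyadic decomposition, we may suppose that $|\alpha_\pi|\asymp\alpha$ and $\sum_{\mathbf x\sim\pi}m_{\mathbf x}\asymp m$ for all $\pi\in\Pi$. We may then restrict to the points that lie in $\asymp M$ tubes. These have total weight $O(m|\Pi|/M)$. The function $\langle g,e(\phi_{\mathbf x})\rangle$ is band-limited at unit scale, so \eqref{eq:ref} also bounds the sum of its sixth powers over these points. By H\"older's inequality, the left side is
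\[
\prec(m|\Pi|/M)^{2/3}(M^2\alpha^6|\Pi|)^{1/3}=m^{2/3}\alpha^2|\Pi|.\qedhere
\]
\end{proof}

\begin{lemma}[Variable coefficients]\label{lem:var}
Let $(\phi_p)$ be admissible at scale $S$, with $T^{1/10}\le S\le T$ and $|\cP|\ll T^2$. If $g=\sum_{|y_\pi|\le3/2}\alpha_\pi g_\pi$, then
\[
\sum_p|\langle g,e(\phi_p)\rangle|^2\prec Q(1)^{1/3}\sum_\pi|\alpha_\pi|^2m(\pi)^{2/3}.
\]
\end{lemma}

\begin{proof}
Split $\cP$ into $O(Q(1))$ families that are $1$-spaced for $d$. By H\"older's inequality it is enough to treat one of them, so we assume $Q(1)\ll1$.

Fix a small $\theta>0$. We prove the bound with an extra factor $T^{O(\theta)}$, for all $S\ge T^{\theta/2}$. If $S\le T^\theta$ it follows from Cauchy--Schwarz, since each $p$ is related to $\prec S$ packets and $m(\pi)\prec S^2$. It now suffices to pass from scale $S'=S^{2/3}$ to scale $S$, as this step is used only $O_\theta(1)$ times. The range of the centers $y_\pi$ grows by $o(1)$ in each step.

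Choose a maximal $S'$-spaced set of points $p_i$, and partition $\cP$ into sets $\cP_i$ within distance $S'$ of them. By \eqref{eq:adm}, the family $(\phi_p-\phi_{p_i})_{p\in\cP_i}$ is admissible at scale $S'$. Let $m_i$ be its counting function. Expanding $ge(-\phi_{p_i})$ into packets $\pi'$ at scale $S'$, we are left to bound
\[
\sum_i\sum_{\pi'}m_i(\pi')^{2/3}|\langle g,g_{\pi'}e(\phi_{p_i})\rangle|^2.
\]

Fix a center $y_{\pi'}=y_0$, and substitute $y=y_0+v/\sqrt{S'}$. Since $S=S'^{3/2}$, the function $g_{\pi'}e(\phi_{p_i})$ becomes $S'^{1/4}A(v)e(x_1v+x_2v^2)$, with $A$ smooth at scale $1$ and
\[
x_1=\frac{\xi_{\pi'}+\phi'_{p_i}(y_0)}{\sqrt{S'}},\qquad x_2=\frac{\phi''_{p_i}(y_0)}{2S'}\ll S^{1/3}.
\]
Only the $g_\pi$ with $y_\pi=y_0+O(1/\sqrt{S'})$ matter, and they become packets at scale $S^{1/3}$. Expanding $A$ in a Fourier series removes it, at the cost of shifting $x_1$ by $O(T^\eps)$.

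Because the $p_i$ are $S'$-spaced, each unit square contains $\prec1$ of the points $\mathbf x$ with $m_i(\pi')\ne0$. Apply Lemma \ref{lem:ciw} with the weights $m_i(\pi')$. If $p$ is counted by $m_i(\pi')$, then
\[
\phi_p'(y)=\sqrt{S'}\big(x_1+2x_2v+O(T^\eps)\big)\qquad\text{for }v\ll1.
\]
So $\mathbf x\sim\pi$ implies $p\sim\pi$, with $2\eps$ in place of $\eps$. Each $p$ is counted for $\prec1$ packets $\pi'$ centered at $y_0$, and each $\pi$ occurs for $O(1)$ centers $y_0$. Summing over $y_0$ completes the step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Let $\Xi=\sum c_pe(\phi_p)$. The integral is at most $\sum_{|y_\pi|\le3/2}|\langle\Xi,g_\pi\rangle|^2$. Call $\pi$ \emph{heavy} if $m(\pi)>T^{2\eps}BS^{1/2}/\Delta$. By Lemma \ref{lem:var} and duality, the other packets contribute at most the first term in the theorem.

Put $r_0=T^\eps S^{1/2}$. Take a Schwartz function $\beta\ge\mathbf 1_{[-2,2]}$ with $\widehat\beta$ compactly supported, and let
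\[
m(y,\xi)=\sum_p\beta\big((\phi_p'(y)-\xi)/r_0\big).
\]
Then $m(\pi)\le m(y,\xi)$ on the rectangle of area $\asymp1$ attached to $\pi$. The part of $m(y,\xi)$ with frequency $O(1/\Delta)$ in $\xi$, cut off smoothly, is $O(Br_0/\Delta)$. So on the rectangle of a heavy packet the remaining part dominates. By Plancherel's theorem, the heavy packets contribute
\[
\ll S^{-1/2}\sum_{\pi\text{ heavy}}m(\pi)^2\ll S^{-1/2}r_0^2\int_{1/\Delta\ll|v|\ll1/r_0}\int_{-7/4}^{7/4}\Big|\sum_pe(v\phi_p'(y))\Big|^2dy\,dv.
\]
Restrict smoothly to $|v|\asymp1/r$, smooth the cutoff in $y$, and open the square. In the variables $(rv,y)$, the phase $v\phi'_{pp'}(y)$ has gradient $\gg d(p,p')/r$ and derivatives $\ll d(p,p')/r$, by \eqref{eq:adm}. The double integral over this range is therefore
\[
\ll r^{-1}\sum_{p,p'}(1+d(p,p')/r)^{-10}\ll|\cP|\,Q(r)/r.
\]
This gives the second term.
\end{proof}

\section{Concentration of the translates}

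Fix a small $\eta>0$. Let $\cW$ be a $1$-spaced set of points $t\asymp T$ with $|L_Y(t)|\ge V\ge1$, and write
\[
R=|\cW|,\qquad\lambda=RV^2/T.
\]
Proposition \ref{prop:short} gives $\lambda\prec1$. Let $J$, $H$ and $X=TJ/H$ satisfy
\begin{equation}\label{eq:param}
T^{\eta/2}/\lambda\le J\le T^{3/4},\qquad T^\eta J\le H\le T^{-\eta}X.
\end{equation}
Suppose that $0<\delta\ll1$ is such that, for every fixed cutoff $\chi$,
\begin{equation}\label{eq:delta}
\int_{\operatorname{dist}(t,\cW)\ll X}|L_Y(t)|^2\,dt\prec\delta T.
\end{equation}
The value $\delta=1$ is always allowed. Choose $|c_t|=1$ with $c_tL_Y(t)>0$. Partition $\R$ into intervals $I$ of length $X$, and put
\[
g_I(u)=\sum_{t\in\cW\cap I}c_te(-tu),\qquad F_{\gamma,I}(t')=\int A_\gamma(u)g_I(G_\gamma(u))e(t'u)\,du.
\]
The large sieve and \eqref{eq:G} give
\begin{equation}\label{eq:mass}
\sum_{\gamma\in\cG}\sum_I\|F_{\gamma,I}\|_2^2\ll JR.
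\end{equation}
We show that a definite part of this mass lies near $\cW$. The gain of $1/\delta$ below will compensate for an uneven distribution of $\cW$.

\begin{proposition}\label{prop:conc}
Let $\cW^*$ be the $2T^\eps H$-neighborhood of $\cW$. Then
\[
\sum_{\gamma\in\cG}\sum_I\int_{\cW^*}|F_{\gamma,I}(t')|^2\,dt'\succ\frac{\lambda^2}\delta JR.
\]
\end{proposition}

\begin{proof}
Let $\omega$ run over a partition of unity in $u$, smooth at scale $1/H$, with supports of length $O(1/H)$. A \emph{box} is a pair $(\omega,I)$ with $e^u\asymp Y$ on the support of $\omega$, and $t\asymp T$ on $I$. Put
\[
M(\omega,I)=\int_{I^+}|\cL(\omega^+(u)e(-tu))|^2\,dt,
\]
where $\omega^+$ and $I^+$ are enlargements by a large constant factor.

Multiplication by $\omega^+$ moves frequencies by at most $T^\eps H<X$, and the $\omega^+$ have bounded overlap. So by Plancherel's theorem, $\sum_\omega M(\omega,I)$ is bounded by the integral of $|L_Y|^2$ over an $O(X)$-neighborhood of $I$, for a wider cutoff $\chi$. The sum of $M$ over all boxes is thus $\prec T$, and its sum over the boxes with $I\cap\cW\ne\emptyset$ is $\prec\delta T$.

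Let $v=(\gamma_v,\omega,I)$ run over the triples with $\gamma_v$ in the list of Lemma \ref{lem:cover} and $I\cap\cW\ne\emptyset$. Put $g_v=\chi_Y\omega_{\gamma_v}\omega g_I$, and omit the triples with $g_v=0$. Then
\begin{equation}\label{eq:pieces}
\sum_v\cL(g_v)\succ JRV,\qquad\sum_v\|g_v\|_2^2\ll JR.
\end{equation}
The function $\gamma_vg_v$ is supported on an interval of length $O(1/H)$. Its terms have instantaneous frequencies $tz(u)$, which vary by $O(X+TJ/H)=O(X)$. Assign $v$ to a box $\square$ containing one of these positions and frequencies. Let $m_\square$ be the number of triples assigned to $\square$, and let $g_\square=\sum_{v\in\square}\gamma_vg_v$. A given matrix occurs in $O(1)$ triples of a given box.

By integration by parts, $g_\square$ lives in the enlargement of $\square$, in both position and frequency. In the same way, for each $v=(\gamma_v,\omega,I)\in\square$, the function $\gamma_v^{-1}g_\square$ lives in the enlargement of $(\omega,I)$. Fourier inversion and \eqref{eq:inv} give $|\cL(g_\square)|^2\ll M_\square\|g_\square\|_2^2$, where $M_\square$ is the least of $M(\square)$ and all these $M(\omega,I)$.

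Each $(\omega,I)$ occurs in $O(J)$ triples. So with $\mu_\square=m_\square+J\delta$ we have $\sum\mu_\square M_\square\prec J\delta T$. By \eqref{eq:inv}, \eqref{eq:pieces} and Cauchy--Schwarz,
\begin{equation}\label{eq:gram}
\frac{J\lambda R}\delta\prec\sum_\square\frac{\|g_\square\|_2^2}{\mu_\square}\le\sum_\square\frac1{\mu_\square}\sum_{v,v'\in\square}|\langle\gamma_vg_v,\gamma_{v'}g_{v'}\rangle|.
\end{equation}

For such a pair, $\gamma=\gamma_{v'}^{-1}\gamma_v$ is regular on the support of $g_v$, and $J_\gamma\ll J$ by \eqref{eq:z}. There are $O(1)$ possibilities with $\gamma\notin\cG$. By \eqref{eq:pieces} they contribute $O(R/\delta)$, which we may discard because $J\lambda\ge T^{\eta/2}$.

For the other pairs, change variables by $\gamma_v$. This multiplies $g_v$ by a function that is smooth at scale $1/J$. So the inner product is $O(\|g_v\|_2\|P\gamma^{-1}g_{v'}\|_2)$, where $P$ is the projection to frequencies within $T^\eps H$ of $\cW$. Now
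\[
\sum_\square\sum_{v,v'\in\square}\frac{\|g_v\|_2^2}{\mu_\square^2}\le\frac1{J\delta}\sum_v\|g_v\|_2^2\ll\frac R\delta.
\]
Another application of Cauchy--Schwarz to \eqref{eq:gram} therefore gives
\[
\sum_{v,v'}\|P\gamma^{-1}g_{v'}\|_2^2\succ J^2\lambda^2R/\delta.
\]

Write $v'=(\gamma_{v'},\omega',I')$. Each $(\gamma,\omega',I')$ arises from $O(J)$ pairs. Moreover, $\gamma^{-1}g_{v'}$ is the product of $A_\gamma\cdot(g_{I'}\circ G_\gamma)$ and a function smooth at scale $1/H$, supported where $\omega'\circ G_\gamma\ne0$. The second factor moves frequencies by at most $T^\eps H$, so we may first project the first factor to $\cW^*$. As $\omega'$ varies, the supports have bounded overlap. Hence the last sum is $\ll J\sum_{\gamma,I'}\int_{\cW^*}|F_{\gamma,I'}|^2$, as required.
\end{proof}

\section{Large value estimates for $L(\frac12+it)$}

We now prove Theorem \ref{thm:large}. By Lemma \ref{lem:afe} and the pigeonhole principle, it suffices to show that every set $\cW$ as in the previous section satisfies
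\begin{equation}\label{eq:goal}
\lambda V^4\prec T\qquad\text{and}\qquad\lambda V\prec T^{3/16}.
\end{equation}

For the first bound we may assume $V\ge T^{1/4}$, so that $\lambda\ge T^{-1/2}$. Apply Proposition \ref{prop:conc} with $J=T^\eta/\lambda$, $H=T^\eta J$ and $\delta=1$. Estimating trivially by Lemma \ref{lem:kernel} and \eqref{eq:G} gives $\lambda^2\prec R^2H/T$. This is $\lambda V^4\prec T^{1+2\eta}$, and $\eta$ is arbitrary.

Suppose that the second bound fails. After decreasing $V$ and discarding points, we may assume that
\[
\lambda V\asymp T^{3/16+\kappa}
\]
for a small fixed $\kappa>0$. The first bound then shows that $\lambda\ge T^{-1/12}$. Take $\eta$ much smaller than $\kappa$, and set
\[
J=\frac{T^\eta}\lambda,\qquad
H=\begin{cases}T^{-\eta}\lambda V^2&\text{if }\lambda\ge T^{-1/16},\\T^{-\eta}\lambda^{3/2}V^2&\text{if }\lambda<T^{-1/16},\end{cases}
\qquad X=\frac{TJ}H,\qquad Z=\sqrt{TJ}.
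\]
Up to factors $T^{O(\kappa)}$, we have $H\in[T^{3/8},T^{7/16}]$, $Z\in[T^{1/2},T^{13/24}]$ and $X\in[T^{5/8},T^{2/3}]$. In particular \eqref{eq:param} holds, and $H^3\ge T$.

\subsection{The distribution of $\cW$}

Let $n(\ell)$ be the largest number of points of $\cW$ in an interval of length $\ell$, and put $\rho(\ell)=n(\ell)/\ell$. Then $\rho(\ell')\ll\rho(\ell)$ for $\ell'\gg\ell$.

Pigeonhole in nested dyadic grids, at the scales $H$, $Z$, $X$ in this order. We may then assume that, at each of these scales $\ell$, every occupied grid interval contains $\asymp n(\ell)$ points. This changes $R$ and $\lambda$ by logarithmic factors only. We keep the values of $J,H,Z,X$.

The occupied $Z$-intervals have total length $\asymp R/\rho(Z)$. Since $Z^2\ge T/\lambda$, Proposition \ref{prop:short} shows that this length is $\succ\lambda T$. Therefore
\begin{equation}\label{eq:rho}
\rho(\ell)\prec V^{-2}\qquad\text{for }\ell\gg Z.
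\end{equation}
Put $\delta=R/(T\rho(X))$. Then $\lambda\prec\delta\ll1$, and Proposition \ref{prop:short} gives \eqref{eq:delta}.

By placing a bump on each occupied $H$-interval, we obtain a majorant $b\ge\mathbf 1_{\cW^*}$ with $\|b\|_1\prec R/\rho(H)$ and frequencies $O(1/H)$. Its mean over any interval of length $\ell\gg H$ is $\prec\rho(\ell)/\rho(H)$. Decompose $b=b_0+\sum_hb_h$ smoothly, where $b_0$ has frequencies $O(1/X)$, and $b_h$ has frequencies of size $\asymp1/h$ for dyadic $H\ll h\ll X$. Then
\begin{equation}\label{eq:bh}
\|b_0\|_\infty\prec H\rho(X)\prec T^{-\eta}\frac{\lambda^2}\delta,\qquad\|b_h\|_2^2\le\|b_h\|_1\|b_h\|_\infty\prec\frac{R\rho(h)}{\rho(H)^2}.
\end{equation}
By \eqref{eq:mass}, the term $b_0$ cannot account for the lower bound in Proposition \ref{prop:conc}. Hence for some $h$,
\begin{equation}\label{eq:high}
\frac{\lambda^2}\delta JR\prec\sum_{\gamma\in\cG}\Big|\int b_h(t')\sum_I|F_{\gamma,I}(t')|^2\,dt'\Big|.
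\end{equation}

\subsection{The phases attached to pairs}

Fix $\gamma\in\cG$. Insert Lemma \ref{lem:kernel} in \eqref{eq:high} and open the square. A pair $p=(t_1,t_2)$ has phase $\phi_p=\Phi(t_1,\cdot)-\Phi(t_2,\cdot)$. By \eqref{eq:mixed}, its derivative in $t'$ has size $|t_1-t_2|/(TJ_\gamma)$. Integration by parts therefore leaves only the pairs with
\[
|t_1-t_2|\asymp TJ_\gamma/h.
\]
Put $D=TJ/h$, so that $H\ll D\ll X$. There are $O(Rn(D))$ such pairs, and by symmetry we may take $t_1>t_2$.

Cut the range of $t'$ into intervals whose length is a small multiple of $T_\gamma$. Each pair is active on $O(1)$ of them. On one such interval we use coordinates $w$ for $t$ and $y$ for $t'$, chosen as follows.

If $c=0$, take $w=t/T_\gamma$ and $y=t'/T_\gamma$. If $c\ne0$, take $w=\sqrt{t/T}$ and $y=\sqrt{t'/T}$. By \eqref{eq:mixed} we have $\partial_w\partial_y\Phi=\pm(T_\gamma/\Lambda)K(w,y)$. Up to a constant factor $\asymp1$, the function $K$ equals
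\[
\frac1{|w-y|}\qquad\text{or}\qquad\Big(1+\frac{w^2/y^2+y^2/w^2}{2|\sigma|}\Big)^{-1/2},
\]
respectively. In both cases $K\asymp1$, its derivatives are $O(\Lambda^{-2})$, and
\begin{equation}\label{eq:curv}
|\partial_w\partial_y\log K|\asymp\Lambda^{-2}.
\end{equation}
Indeed, in the second case this derivative is $(wy^{-3}+yw^{-3})/|\sigma|+O(\sigma^{-2})$. After a bounded affine change, we may assume that $y\in[-1,1]$ and that these estimates hold for $y\in[-2,2]$.

\begin{lemma}\label{lem:adm}
The phases $\phi_p$ are admissible at scale $S=T_\gamma/(h\Lambda^2)$, and
\[
Q(r)\ll n(r\Lambda)\,n(rh\Lambda^2).
\]
For each $y$, an interval of length $H/\Lambda$ contains $O(Rn(H))$ of the numbers $\phi_p'(y)$.
\end{lemma}

\begin{proof}
We have $\phi_p'(y)=\pm(T_\gamma/\Lambda)\int_{w_2}^{w_1}K(w,y)\,dw$, with $w_1-w_2\asymp\Lambda/h$. So $\phi_p^{(k)}\ll S$ for $k\ge2$.

Fix $y$, and parametrize real pairs $p$ by $w_2$ and $\xi=\phi_p'(y)$. In these coordinates $\partial_\xi\phi_p^{(k)}(y')\ll1$, while
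\[
\partial_{w_2}\phi_p^{(k)}(y')=\pm\frac{T_\gamma}\Lambda K(w_2,y)\bigg[\frac{\partial_y^{k-1}K(w,y')}{K(w,y)}\bigg]_{w=w_2}^{w=w_1}\ll S.
\]
For $k=2$ and $y'=y$, the last expression has constant sign and size $\asymp S$, by \eqref{eq:curv}. It follows that
\[
|\phi'_{pp'}(y)|+|\phi''_{pp'}(y)|\asymp|\xi-\xi'|+S|w_2-w_2'|,
\]
and that \eqref{eq:adm} holds.

A $d$-ball of radius $r$ confines $t_2$ to an interval of length $O(rT_\gamma/S)=O(rh\Lambda^2)$. For fixed $t_2$, an interval of length $r$ for $\xi$ confines $t_1$ to an interval of length $O(r\Lambda)$. Both counts follow.
\end{proof}

Our parameters satisfy $T^{1/10}\le S\le T$ and $H/\Lambda\ge S^{1/2}$. Apply Theorem \ref{thm:mean} with $\Delta=H/\Lambda$. The amplitudes $A(t_1,t')\overline{A(t_2,t')}$ are removed by a Fourier expansion in $y$. Since $\Lambda\ll J$ and $T_\gamma\ll T$, the bracket in that theorem is $O(\cE_1+\cE_2)$, where
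\[
\cE_1=\big(n(J)n(hJ^2)\big)^{1/3}\big(R\rho(H)\sqrt{T/h}\big)^{2/3},\qquad\cE_2=n(H)\,n(J\sqrt{Th}).
\]
By Cauchy--Schwarz, the term $\gamma$ of \eqref{eq:high} is
\[
\prec(TJ_\gamma)^{-1}\|b_h\|_2\big(TRn(D)(\cE_1+\cE_2)\big)^{1/2}.
\]
Sum over $\gamma$ by \eqref{eq:G}, square, and use \eqref{eq:bh}. We obtain
\begin{equation}\label{eq:main}
\lambda^4\prec\frac{\delta^2\rho(h)n(D)}{T\rho(H)^2}(\cE_1+\cE_2).
\end{equation}

\subsection{Conclusion}

We now suppress factors $T^{O(\eta)}$, so that $J=1/\lambda$ and $RJ=T/V^2$. We need two bounds for $n(D)$:
\begin{equation}\label{eq:nD}
\delta n(D)\ll\delta n(X)\prec\frac T{HV^2},\qquad\frac{\rho(h)}{\rho(H)}n(D)\prec\frac D{V^2}.
\end{equation}
To see the second, recall that $hD=Z^2$ and that $\rho(h),\rho(D)\ll\rho(H)$. Then apply \eqref{eq:rho} to the larger of $h$ and $D$.

Suppose first that $\cE_1\ge\cE_2$. Put $\Theta=n(J)\rho(hJ^2)/\rho(H)$, so that $\cE_1=\rho(H)(RJ)^{2/3}(T\Theta)^{1/3}$. Then \eqref{eq:main} and the first bound in \eqref{eq:nD} give
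\[
\lambda^4\prec TV^{-10/3}H^{-1}\Theta^{1/3}.
\]
If $\lambda\ge T^{-1/16}$, then $H=\lambda V^2$ and $\Theta\ll J$, so $(\lambda V)^{16/3}\prec T$. Otherwise $H=\lambda^{3/2}V^2$ and $HJ^2\ge Z$. In that case \eqref{eq:rho} and $n(J)\le n(H)$ give $\Theta\prec HV^{-2}=\lambda^{3/2}$, so $\lambda^5V^{16/3}\prec T$. In both cases $\lambda V\prec T^{3/16}$.

Suppose next that $\cE_2\ge\cE_1$. Since $J\sqrt{Th}\gg X$, we have $\delta n(J\sqrt{Th})\ll RJ\sqrt{h/T}$. Inserting this and the geometric mean of the two bounds \eqref{eq:nD} in \eqref{eq:main}, we get
\[
\lambda^4\prec\frac1{V^2}\sqrt{\frac{TD}H}\cdot\frac H{V^2}\sqrt{\frac hT}=\frac{\sqrt{THJ}}{V^4}.
\]
If $\lambda\ge T^{-1/16}$, this says $(\lambda V)^3\prec T^{1/2}\lambda^{-1}\le T^{9/16}$. Otherwise it says $(\lambda V)^3\prec T^{1/2}\lambda^{-3/4}\le T^{9/16}$, because $\lambda\ge T^{-1/12}$.

Thus in every case $\lambda V\prec T^{3/16+O(\eta)}$, with an absolute constant in the exponent. This contradicts $\lambda V\succ T^{3/16+\kappa}$. Hence \eqref{eq:goal} holds, and Theorem \ref{thm:large} is proved.\qed

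\section{Moment bounds}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
The set of $t\in[T,2T]$ with $|L(\frac12+it)|\ge V$ has measure at most $2N(T,V)$, and it is empty for $V\ge T$. By Theorem \ref{thm:large},
\[
\int_T^{2T}|L(\tfrac12+it)|^3\,dt\ll T+\sum_{1\le V=2^j\le T}V^3N(T,V)\prec T^{19/16}.
\]
Summing over dyadic ranges of $T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeta}]
The preceding argument with $L=\zeta^2$ gives the sixth moment. For a non-Galois cubic field, $\zeta_K(s)=\zeta(s)L(s,f_K)$. Here $f_K$ is a dihedral cusp form, which is holomorphic of weight one if $K$ has a complex place, and a Maass form otherwise. H\"older's inequality gives
\[
\int_0^T|\zeta_K(\tfrac12+it)|^2\,dt\le\Big(\int_0^T|\zeta(\tfrac12+it)|^6\,dt\Big)^{1/3}M_3(T,f_K)^{2/3}\prec T^{19/16}.\qedhere
\]
\end{proof}

\end{document}
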